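# The turbulent flame speed of the curvature G-equation in planar incompressible flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the curvature G-equation homogenizes in every Lipschitz periodic incompressible flow in the plane, for every Markstein number and every flow intensity, with or without the physical cutoff. This settles a conjecture of Gao, Long, Xin and Yu. We also prove homogenization for unsteady flows and for three classes of random flows of arbitrary intensity. The main tool is a monotonicity formula for the weighted burnt area, which follows from a localized Gauss–Bonnet inequality. In three dimensions, we show that the flame speed fails to exist for strong near-integrable ABC flows.

## 1. Introduction

The curvature G-equation of turbulent combustion is

$$G_t+F(D^2G,DG)+V(x,t)\cdot DG=0,\qquad F=(1-d\kappa)_+|DG|,\quad \kappa=\operatorname{div}\frac{DG}{|DG|}.\tag{1}$$

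Here $d>0$, $V$ is the fluid velocity, and $\{G<0\}$ is the burnt region. All our planar results also hold without the cutoff, that is, for $F=(1-d\kappa)|DG|$. We treat both cases together.

Let $u_p$ be the solution with initial data $p\cdot x$. The basic question is whether $-u_p(x,t)/t$ converges to a constant $\bar H(p)$, the turbulent flame speed.

More strongly, we say that (1) *homogenizes* if there is a continuous, positively 1-homogeneous $\bar H$ with the following property. For every bounded uniformly continuous $g$, the solutions of

$$G^\varepsilon_t+F(\varepsilon D^2G^\varepsilon,DG^\varepsilon)+V(x/\varepsilon,t/\varepsilon)\cdot DG^\varepsilon=0,\qquad G^\varepsilon(\cdot,0)=g,$$

converge locally uniformly to the solution of $G_t+\bar H(DG)=0$ with data $g$.

### Previous results

For $d=0$, homogenization is known for periodic incompressible flows [CNS, XY], steady random flows [NN, CS], and random flows that decorrelate in time [BIN].

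For curvature motion with a positive scalar forcing and no drift, it is known under a coercivity condition [LS, AC], and in the plane without that condition [CM]. Feldman [F] obtained planar front speeds in the corresponding random model. Fischer and Ingmanns [FI] allow random obstacles, assuming an effective minimum speed.

Much less is known when $d>0$ and the drift is large.

- Planar shear flows reduce to an ODE.
- Gao, Long, Xin and Yu [GLXY] proved that $\bar H(p)$ exists for the steady cellular flow, with cutoff, by a game analysis of its streamlines. They discussed extensions to other steady flows and conjectured that all smooth periodic incompressible planar flows can be covered. They left general initial data open.
- Mitake, Mooney, Tran, Xin and Yu [MMTXY] showed that $\bar H(p)$ fails to exist for strong three-dimensional shear flows.

Both [GLXY] and [MMTXY] ask what happens for ABC flows. See [XYR] for a survey.

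### New results

Call $V\in C(\mathbb R^2\times\mathbb R;\mathbb R^2)$ *admissible* if $\operatorname{div}_xV=0$, $|V|\le M$, and $V$ is $L$-Lipschitz in $x$. The constants $M,L\ge1$ are arbitrary. Outside the periodic setting we use a small mean drift condition as in [BIN]: for some $R_0>0$ and $\theta\in(0,1]$,

$$\Big|\frac1{\pi R_0^2}\int_{B_{R_0}(x)}V(y,t)\,dy\Big|\le1-\theta\qquad\text{for all }x,t.\tag{D}$$

Every flow with a bounded stream function satisfies (D), whatever its intensity.

Write $E_t$ for the evolution of an open set $E$ under (1).

**Theorem 1 (waiting time).** *Let $V$ be admissible and satisfy (D). There are $\ell,T\ge1$, depending only on $d,M,R_0,\theta$, such that if $E$ is a union of open discs of radius $2\ell$, then*

$$E_t+\bar B_1\subset E_{t'}\qquad\text{whenever } t\ge0,\ t'\ge t+T.$$

**Theorem 2 (periodic flows).** *Let $V$ be admissible and $\mathbb Z^2$-periodic in $x$.*

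*(a) For all $p$ and $t\ge 0$, $\operatorname{osc}_x(u_p(x,t)-p\cdot x)\le C(d,M)|p|$.*

*(b) If $V$ is steady or time-periodic, then (1) homogenizes, and $|u_p(x,t)-p\cdot x+t\bar H(p)|\le C|p|$ for all $x$ and $t\ge0$.*

*(c) If $V$ is random, and stationary and ergodic in time, then (1) homogenizes almost surely with a deterministic $\bar H$.*

Part (b) proves the conjecture of [GLXY]. For statistically stationary planar flows, part (c) answers the question of Kerstein, Ashurst and Williams on convergence of the time-averaged burning rate (see [XYR, §1.2]). For random fields, the constants $M,L,R_0,\theta$ are always deterministic.

**Theorem 3 (random flows).** *Let $V$ be a random admissible field satisfying (D), whose law is invariant under space-time translations. Assume one of the following:*

*(a) $V$ has finite range of dependence in time;*

*(b) $V$ is steady and has finite range of dependence in space;*

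*(c) $V$ is steady and ergodic, and its law is rotation invariant.*

*Then (1) homogenizes almost surely, with a deterministic $\bar H$ that is positive on $S^1$. In cases (a) and (b), for $|p|=1$ and $r\ge1$, the time $\tau$ at which the evolution of $\{p\cdot x<-r\}$ reaches the origin satisfies*

$$\mathbb P\big(|\tau-r/\bar H(p)|>Cr^{2/3}+\lambda\sqrt r\big)\le2e^{-c\lambda^2}\qquad(\lambda>0).$$

For example, the stream function may be any multiple of the mollified indicator of a Poisson union of unit balls, in space or in space-time.

**Theorem 4 (ABC flows).** *Fix $b,c,d>0$ and let*

$$V=(a\sin x_3+c\cos x_2,\ b\sin x_1+a\cos x_3,\ c\sin x_2+b\cos x_1).$$

*There are $a_0,A_0>0$ such that, for $0\le a\le a_0$ and $A\ge A_0$, the flame speed $\bar H(e_3)$ does not exist for the cutoff equation in $\mathbb R^3$ with velocity $AV$.*

This answers Question 2 of [MMTXY] negatively in the near-integrable range. We do not settle the case $a=b=c$, nor general ergodic planar flows outside Theorem 3.

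### The idea

An incompressible flow preserves area. So the burnt area grows at rate at least $\int(1-d\kappa)=\text{length}-2\pi d\chi$, where $\chi$ is the Euler characteristic. Burnt components can merge but cannot split, so the last term is harmless. We localize this computation with an exponential weight and justify it for viscosity solutions.

Volume growth and isoperimetry were used for $d=0$ in [CNS, BIN], and connectedness was used in a different way in [CM]. Our passage from Theorem 1 to Theorem 3 adapts the martingale method of [AC], the iterated localization of [F], and the use of round limit shapes in [LZ].

## 2. Preliminaries

We use the standard theory of level-set equations [CGG, ES, GGIS, CIL]; see also [GLXY, §2]. Uniformly continuous data have a unique viscosity solution, comparison holds, and solutions are stable under convergence of the data and of $V$. Composition with a continuous nondecreasing function preserves sub- and supersolutions. We call this *relabeling*.

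For an open set $E=\{G(\cdot,s)<0\}$, the set $\Phi_{s,t}E=\{G(\cdot,t)<0\}$ depends only on $E$. The maps $\Phi_{s,t}$ are monotone, satisfy the semigroup law, and commute with increasing unions. We write $E_t=\Phi_tE=\Phi_{0,t}E$.

Comparison with $\pm\big(\sqrt{\delta^2+|y-x|^2}+(1+M+d/\delta)t\big)$, optimized in $\delta$ and applied to sublevel sets, gives

$$\min_{\bar B_{\rho(t)}(x)}G(\cdot,s)\le G(x,s+t)\le\max_{\bar B_{\rho(t)}(x)}G(\cdot,s),\qquad\rho(t)=(1+M)t+2\sqrt{dt}.\tag{2}$$

Let $\mathcal C_t$ be the level-set flow with normal velocity $-d\kappa$, acting on functions or on open sets. By Grayson's theorem [Gr], finitely many disjoint smooth Jordan curves stay smooth, embedded and disjoint under this motion, each until it shrinks to a point. The level-set flow agrees with this classical evolution [ES].

## 3. The monotonicity formula

Assume (D) and set $\ell=1+2(30d+MR_0)/\theta$. For a fixed $z\in\mathbb R^2$, put

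$$\phi(x)=e^{-\sqrt{1+|x-z|^2/\ell^2}},\qquad\mu(E)=\int_E\phi,\qquad P(E)=\int\phi\,d|D1_E|.$$

Note that $|D\phi|\le\phi/\ell$. Let $\mathcal A$ be the class of open sets all of whose components have area greater than $\pi\ell^2$. It is closed under unions and under area-preserving homeomorphisms.

**Proposition 5.** *If $E\in\mathcal A$, then $E_t\in\mathcal A$ for all $t\ge0$, and for every $z$,*

$$\mu(E_{t_2})-\mu(E_{t_1})\ge\frac\theta2\int_{t_1}^{t_2}P(E_t)\,dt\qquad(0\le t_1\le t_2).\tag{3}$$

We first prove two lemmas.

**Lemma 6.** *(i) For every bounded measurable $E$,*

$$\Big|\int_EV\cdot D\phi\Big|\le(1-\theta+MR_0/\ell)P(E).$$

*(ii) If $\Omega\in\mathcal A$ is bounded and smooth, then*

$$\int_{\partial\Omega}\phi\kappa\le\frac{\pi+1}{\ell}P(\Omega).$$

*Proof.* (i) Write $V(\cdot,t)=D^\perp\Psi$, and let $\bar\Psi(x)$ be the average of $\Psi$ over $B_{R_0}(x)$. Then $|D\bar\Psi|\le1-\theta$ and $|\Psi-\bar\Psi|\le MR_0$. Apply the divergence theorem to

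$$V\cdot D\phi=\operatorname{div}\big(\phi D^\perp\bar\Psi-(\Psi-\bar\Psi)D^\perp\phi\big).$$

(ii) We may assume that $\Omega$ is connected and $z=0$. Write $\phi=f(|x|)$, $r_*=\sup_\Omega|x|$ and $k(r)=\int_{\partial\Omega\cap B_r}\kappa$. Then

$$\int_{\partial\Omega}\phi\kappa=\int_0^\infty|f'(r)|\,k(r)\,dr.$$

For $r>r_*$ we have $k(r)=2\pi\chi(\Omega)\le2\pi$.

For almost every $r<r_*$, the circle $\partial B_r$ crosses $\partial\Omega$ transversally, in $N(r)$ points. The corners of $\Omega\cap B_r$ are convex, so Gauss–Bonnet gives

$$k(r)+r^{-1}\mathcal H^1(\Omega\cap\partial B_r)\le2\pi\,\#\{\text{components of }\Omega\cap B_r\}.$$

Since $\Omega$ is connected, each of these components borders an arc of $\Omega\cap\partial B_r$. If $N(r)>0$, there are $N(r)/2$ such arcs. If $N(r)=0$, then either $\Omega\cap B_r$ is empty, or it is connected and $\partial B_r\subset\Omega$. In every case $k(r)\le\pi N(r)$.

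The coarea formula on $\partial\Omega$ now gives

$$\int_{\partial\Omega}\phi\kappa\le\pi\int_{\partial\Omega}|D\phi|+2\pi f(r_*).$$

The first term is at most $\pi P(\Omega)/\ell$. The isoperimetric inequality gives $P(\Omega)\ge2\pi\ell f(r_*)$, which bounds the second. ∎

**Lemma 7.** *Let $E\in\mathcal A$ be bounded, $0<h\le1/2$, and $E'=\mathcal C_h(E+B_h)$. Then $E'\in\mathcal A$ and*

$$\mu(E')-\mu(E)\ge(1-30d/\ell)\int_0^hP(E+B_r)\,dr.$$

*Proof.* Let $\varrho=\operatorname{dist}(\cdot,E)$ and $\Gamma=\mu((E+B_h)\setminus E)$. By the coarea formula, $\Gamma\ge\int_0^hP(E+B_r)\,dr$.

*Step 1: a smooth approximation with controlled perimeter.* The function $\varrho^2-|x|^2$ is concave, and $\varrho=0$ on the open set $E$. Hence $\Delta(\varrho^2/2)\le2\cdot1_{E^c}$ in distributions. For $0<\sigma\le h/6$, test this against $\phi\min\{1,(h-\varrho)_+/\sigma\}$. We obtain

$$\frac{h-\sigma}\sigma\,\mu(\{h-\sigma<\varrho<h\})\le(2+h/\ell)\Gamma.$$

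So this layer has $\mu$-measure at most $3\sigma\Gamma/h$.

Choose a smooth 1-Lipschitz $\tilde\varrho$ with $|\tilde\varrho-\varrho|<\sigma/4$. By the coarea formula and Sard's theorem, it has a regular value $r\in(h-3\sigma/4,h-\sigma/4)$ with $P(\{\tilde\varrho<r\})\le6\Gamma/h$. Let $\Omega$ be the union of the components of $\{\tilde\varrho<r\}$ that meet $E$. Then

$$E+B_{h-\sigma}\subset\Omega\Subset E+B_h,\qquad P(\Omega)\le6\Gamma/h.$$

By Brunn–Minkowski, each component of $\Omega$ has area greater than $\pi\ell^2+2\pi\ell(h-\sigma)\ge\pi\ell^2+2\pi dh$.

*Step 2: curve shortening.* Each component of $\Omega(s)=\mathcal C_s\Omega$ stays connected and loses area at rate $2\pi d\chi\le2\pi d$. Hence $\Omega(s)\in\mathcal A$ for $s\le h$.

Both $P(\Omega(s))$ and $\mu(\Omega(s))$ are continuous at the finitely many times when a hole disappears. At other times,

$$\partial_sP(\Omega(s))=-d\int_{\partial\Omega(s)}(\phi\kappa^2+\kappa\,\partial_\nu\phi)\le\frac d{4\ell^2}P(\Omega(s)).$$

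Thus $P(\Omega(s))\le7\Gamma/h$ for $s\le h$. By Lemma 6(ii),

$$\mu(\Omega(h))-\mu(\Omega)=-d\int_0^h\!\!\int_{\partial\Omega(s)}\phi\kappa\ \ge\ -\frac{7(\pi+1)d}\ell\,\Gamma\ \ge\ -\frac{30d}\ell\,\Gamma.$$

Let $\sigma\to0$ along a sequence for which $\Omega$ increases to $E+B_h$. Then $\Omega(h)$ increases to $E'$. So $E'\in\mathcal A$ and $\mu(E')\ge\mu(E)+(1-30d/\ell)\Gamma$. ∎

*Proof of Proposition 5. Step 1: a splitting scheme.* Let $X_{s,t}$ be the area-preserving flow of $V$ from time $s$ to time $t$, and let $\mathcal D_hu(x)=\min_{\bar B_h(x)}u$. Put $\mathcal S_hu=\mathcal C_h\mathcal D_hu$ without the cutoff, and $\mathcal S_hu=\min\{u,\mathcal C_h\mathcal D_hu\}$ with it. Define

$$G^h_0=g,\qquad G^h_{k+1}=(\mathcal S_hG^h_k)\circ X_{(k+1)h,kh}.$$

This scheme is monotone and commutes with constants.

To check consistency, let $\varphi$ be smooth and constant outside a compact set. Then $\mathcal D_h\varphi=\varphi-h|D\varphi|+O(h^2)$. Replacing $|D\varphi|$ by a test function $\beta$ within $\delta$ of it changes $\mathcal C_h\mathcal D_h\varphi$ by at most $\delta h+O(h^2)$. Let $\gamma$ be smooth, constant outside a compact set, and strictly above the upper envelope of the curvature operator $d\kappa|D\varphi|$ evaluated on $\varphi$. For small $h$, the function $\varphi-h\beta+s\gamma$, $0\le s\le h$, is a supersolution for $\mathcal C_s$. The same construction works from below.

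Hence $(\varphi-\mathcal S_h\varphi)(y)/h$ is bounded, and its limit points as $h\to0$, $y\to x$ lie between $F_*$ and $F^*$ evaluated at $(D^2\varphi(x),D\varphi(x))$. The transport step contributes $V\cdot D\varphi$.

A monotone, stable and consistent scheme for an equation with comparison converges [BS]. Thus $G^h_k\to G(\cdot,t)$ locally uniformly as $h\to0$ and $kh\to t$.

*Step 2: special sets.* Let $Z$ be a finite union of compact connected sets, each of area greater than $\pi\ell^2$. Take $g=\min\{1,\operatorname{dist}(\cdot,Z)\}$ and $E=Z+B_c$, where $0<c<1$. Each $G^h_k$ equals 1 outside a disc of radius $C+(1+M)kh$, so the convergence is uniform in $x$.

By Lemma 7, the sets $E^h_k=\{G^h_k<c\}$ belong to $\mathcal A$, and

$$\mu(E^h_{k+1})-\mu(E^h_k)\ge\int_{kh}^{(k+1)h}\Big[\Big(1-\frac{30d}\ell\Big)P(E^h_k+B_{t-kh})+\int_{X_{(k+1)h,t}E^h_{k+1}}V\cdot D\phi\Big]dt.$$

For all but countably many $c$, the set $\{G=c\}$ is null in space-time and at the times $t_1,t_2$. For such $c$ and almost every $t$, both sets on the right converge to $E_t$ in $L^1$. Sum over $k$, and use lower semicontinuity of $P$ and Fatou's lemma:

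$$\mu(E_{t_2})-\mu(E_{t_1})\ge\int_{t_1}^{t_2}\Big[\Big(1-\frac{30d}\ell\Big)P(E_t)+\int_{E_t}V\cdot D\phi\Big]dt.$$

Lemma 6(i) and the choice of $\ell$ give (3).

If $G(x,t)<c'<c$, then $x\in\{G^h_k<c'\}\subset E_t$ for small $h$ and $k=\lfloor t/h\rfloor$. Hence $E_t\in\mathcal A$.

*Step 3: general sets.* Every $E\in\mathcal A$ is an increasing union of sets from Step 2. Monotone convergence, lower semicontinuity and Fatou's lemma finish the proof. ∎

## 4. Proof of Theorem 1

Constants in this proof depend only on $d,M,R_0,\theta$, and $\operatorname{Per}$ denotes unweighted perimeter.

Write $E=S+B_{2\ell}$, and let $G$ have data $\operatorname{dist}(\cdot,S)$. Fix $z\in E_t$ and center the weight at $z$. Choose $r\in(\ell,2\ell)$ with $G(z,t)<r$, and put

$$W_s=\{G(\cdot,s)<r\},\qquad U_s=\mathbb R^2\setminus W_s.$$

Proposition 5 applies to $W_s$. Also, $\mathbb R^2\setminus E_s$ lies in the interior of $U_s$.

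*Step 1: $\mu(W_t)\ge c_0>0$.* If $t<1$, then by (2) the set $W_0$ contains a disc of radius $\ell$ at bounded distance from $z$. The claim follows from (3).

Let $t\ge1$ and $s\in[t-1,t]$. By (2), $W_s$ contains a point $y$ with $|y-z|\le\rho(1)$. Since $W_s\in\mathcal A$, every circle about $y$ with radius in $(1/2,1)$ meets $W_s$ in a nonempty relatively open set. This set either has full measure in the circle, or has an indicator of variation at least 2. Slicing in polar coordinates gives

$$|W_s\cap B_1(y)|+\operatorname{Per}(W_s;B_1(y))\ge1.$$

Hence $\mu(W_s)+P(W_s)\ge c$. Integrating over $s$ and using (3) gives $(1+2/\theta)\mu(W_t)\ge c$.

*Step 2: almost everything burns.* Let $\varepsilon>0$. Choose a disc about $z$ whose complement has $\mu$-measure at most $\frac12\min\{c_0,\varepsilon\}$. If $s\ge t$ and $\mu(U_s)\ge\varepsilon$, the relative isoperimetric inequality in this disc gives $P(W_s)\ge c(\varepsilon)$.

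By (3), there is therefore $T_\varepsilon$ such that $\mu(U_s)\le\varepsilon$ for all $s\ge t+T_\varepsilon$. Let $t'\ge t+T_\varepsilon+2$. By (3) again, there is $s\in[t'-2,t'-1]$ with

$$\mu(U_s)+P(U_s)\le C\varepsilon.$$

*Step 3: the remainder lies in small discs.* We use Gustin's boxing argument. Let $R=2(M+d)+3$ and $Z=\bar B_R(z)\setminus E_s$. Each $x\in Z$ is interior to $U_s$, while $|U_s\cap B_1(x)|<\pi/2$ if $\varepsilon$ is small. So $U_s$ fills exactly half of some disc $B_{r_x}(x)$ with $r_x<1$. The relative isoperimetric inequality gives $r_x\le C\operatorname{Per}(U_s;B_{r_x}(x))$.

By compactness and the Vitali lemma, $Z$ is covered by finitely many discs $B_{r_i}(x_i)$ with $\sum r_i\le C\varepsilon$. Two discs whose closures meet lie in one disc whose radius is the sum of their radii. So we may assume that the closures are disjoint.

*Step 4: the remainder disappears.* Fix $\varepsilon$ so small that every $r_i<\min\{d/(2M),\sqrt d\}$, and that the intervals

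$$\big[\,|x_i-z|-r_i,\ |x_i-z|+r_i+(M+d)r_i^2/d\,\big]$$

have total length less than 1. Choose $R'\in(R-1,R)$ outside these intervals, and discard the discs that lie outside $\bar B_{R'}(z)$. For $0\le\sigma\le2$, define

$$w_0(x,s+\sigma)=|x-z|-R'+(M+d)\sigma,\qquad w_i(x,s+\sigma)=r_i^2-|x-x_i|^2-d\sigma.$$

The function $w_0$ is a supersolution where $|x-z|>1$, because $F\ge-d$ there. For $i\ge1$, $w_i$ is a supersolution where $|x-x_i|<d/(2M)$, because there $F\ge2d$ and $|V\cdot Dw_i|\le d$.

The closed sets $\{w_i\ge0\}$, $i\ge0$, lie in these respective regions. They are pairwise disjoint by the choice of $R'$. Thus $w=\max\{0,w_0,w_1,\dots\}$ locally equals zero or a single $(w_i)_+$. By relabeling, $w$ is a supersolution.

The compact set $\{w(\cdot,s)=0\}$ lies in $E_s$. Hence so does $\{w(\cdot,s)<\delta\}$ for some $\delta>0$. Comparison gives $\{w(\cdot,t')<\delta\}\subset E_{t'}$. Since $1\le t'-s\le2$, we have $w(\cdot,t')=0$ on $\bar B_1(z)$. This proves the theorem with $T=T_\varepsilon+2$. ∎

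Iteration gives, for integers $j\ge1$,

$$E_t+\bar B_j\subset E_{t'}\qquad(t'\ge t+jT).\tag{4}$$

**Corollary 8.** *Suppose also that $V$ is steady and $G(\cdot,0)$ is 1-Lipschitz. Then $|G(x,t)-G(y,t)|\le\rho(T)+2\ell$ for all $t\ge0$ and $|x-y|\le1$.*

*Proof.* Let $\tilde G$ have data $\mathcal D_{2\ell}G(\cdot,0)$, so that $0\le G-\tilde G\le2\ell$. Theorem 1, applied to the sublevel sets of $\tilde G$, gives $\tilde G(y,t+T)\le\tilde G(x,t)$. Steadiness, comparison and (2) give $|\tilde G(y,t+T)-\tilde G(y,t)|\le\rho(T)$. Now exchange $x$ and $y$. ∎

## 5. Locality and a homogenization criterion

Here $V$ is any admissible field. The next two lemmas are versions of the localization estimates in [AC, F].

**Lemma 9.** *There is $C_0=C_0(d,M,L)$ with the following property. Let $n\ge1$ and $R=e^{C_0n}$, and let $E,E'$ be open sets with $(E\cap B_R(z))+B_1\subset E'$. If $t\le n$ and $z\in E_t$, then $z\in E'_t$.*

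*Proof.* Take $z=0$, and suppose that $0\in E_{t_0}\setminus E'_{t_0}$ with $t_0\le n$. Let $v$ and $u$ be the solutions with data

$$(1-\operatorname{dist}(\cdot,E^c)/\delta)_+\qquad\text{and}\qquad(1-\operatorname{dist}(\cdot,(E')^c)/\delta)_+.$$

Then $0\le u,v\le1$ and $u(0,t_0)=1$. By relabeling, $v(0,t_0)=0$ if $\delta\le1$ is small. The hypothesis gives $u(x,0)\le v(y,0)$ whenever $|y|\le R-1$ and $|x-y|\le1$.

Put $\lambda=e^{4Lt}$ and $\zeta=4|x|^2/R^2$. On $0\le t\le t_0$, consider

$$u(x,t)-v(y,t)-\lambda|x-y|^4-\zeta(x)-\frac t{2n}.$$

This is nonpositive at $t=0$ and positive at $(0,0,t_0)$. So it has a maximum with $t>0$ and $|x|\le R/2$.

At this point put $w=x-y$ and $q=4\lambda|w|^2w$. The parabolic theorem of sums [CIL, §8] gives symmetric matrices $X,Y$ with

$$\xi\cdot X\xi-\xi'\cdot Y\xi'\le C\lambda|w|^2|\xi-\xi'|^2\qquad\text{for all }\xi,\xi',$$

and

$$\frac1{2n}+4L\lambda|w|^4\le F^*(Y,q)-F_*(X+D^2\zeta,q+D\zeta)+V(y,t)\cdot q-V(x,t)\cdot(q+D\zeta).$$

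The curvature terms in $F_*$ and $F^*$ are evaluated on unit vectors $\xi\perp(q+D\zeta)$ and $\xi'\perp q$. If $q\ne0$, we can choose their signs so that $|\xi-\xi'|\le2\min\{1,|D\zeta|/|q|\}$. Then

$$\lambda|w|^2|\xi-\xi'|^2\le4\lambda|w|^2(|D\zeta|/|q|)^{2/3}\le C\lambda^{1/3}|D\zeta|^{2/3}.$$

The final bound is trivial if $q=0$. The positive part is monotone and 1-Lipschitz, and $(V(y,t)-V(x,t))\cdot q\le4L\lambda|w|^4$. Therefore

$$\frac1{2n}\le C\big(|D\zeta|+|D^2\zeta|+\lambda^{1/3}|D\zeta|^{2/3}\big)\le Ce^{4Ln/3}R^{-2/3}.$$

This is false if $C_0$ is large. ∎

**Lemma 10.** *Let $G,U$ be solutions for times $\ge s$. Suppose that at each time $|U(x,\cdot)-U(y,\cdot)|\le\Lambda$ for $|x-y|\le1$. For $n,t\ge1$ and $K=2e^{C_0n}+2$,*

$$(G-U)(x,s+t)\le\max_{\bar B_{Kt}(x)}(G-U)(\cdot,s)+\Lambda(1+t/n).$$

*The same inequality holds for $U-G$.*

*Proof.* Suppose that $G\le U$ at time $s$ on the disc of radius $e^{C_0n}+1$ about $y$. Apply Lemma 9 to $E=\{U(\cdot,s)<c\}$ and $E'=\{G(\cdot,s)<c+\Lambda\}$, for every $c$. This gives $G\le U+\Lambda$ at $y$ during $[s,s+n]$. Add constants and iterate $\lceil t/n\rceil\le2t$ times. For the reverse inequality, use $E=\{G(\cdot,s)<c\}$ and $E'=\{U(\cdot,s)<c+\Lambda\}$. ∎

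**Proposition 11.** *Let $\bar H$ be a function on a dense set $\Sigma\subset S^1$. Suppose that for each $\eta>0$ there is $K$ with the following property. Given $p\in\Sigma$ and $N\ge1$, for all sufficiently large $t$, all $|x|\le Nt$ and $0\le s\le Nt$, and all solutions $G$,*

$$\min_{y\in\bar B_{Kt}(x)}\big(G(y,s)-p\cdot y\big)-\eta t\ \le\ G(x,s+t)-p\cdot x+t\bar H(p)\ \le\max_{y\in\bar B_{Kt}(x)}\big(G(y,s)-p\cdot y\big)+\eta t.\tag{5}$$

*Then (1) homogenizes.*

*Proof.* For $p,q\in\Sigma$, apply (5) in both directions $p$ and $q$ to $G=u_q$, with $x=0$ and $s=0$. This gives $|\bar H(p)-\bar H(q)|\le K|p-q|+2\eta$. So $\bar H$ extends continuously to $S^1$, and by approximation the hypothesis holds for every $p\in S^1$. Extend $\bar H$ by homogeneity.

Let $G^*$ and $G_*$ be the half-relaxed limits of $G^\varepsilon$. By (2), both attain the data $g$ uniformly. Let a smooth $\varphi$ touch $G^*$ from above at $(x_0,t_0)$, where $t_0>0$, and put $q=D\varphi(x_0,t_0)$. Choose $(x_\varepsilon,t_\varepsilon)\to(x_0,t_0)$ along which $G^\varepsilon\to G^*(x_0,t_0)$.

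If $q\ne0$, fix a small $h>0$. Apply (5) with $p=q/|q|$ to the solution $G^\varepsilon(\varepsilon\,\cdot,\varepsilon\,\cdot)/(\varepsilon|q|)$, taking $(x,s,t)=(x_\varepsilon,t_\varepsilon-h,h)/\varepsilon$. In the limit,

$$\varphi(x_0,t_0)-q\cdot x_0+h\bar H(q)\le\max_{y\in\bar B_{Kh}(x_0)}\big(\varphi(y,t_0-h)-q\cdot y\big)+\eta|q|h.$$

If $q=0$, the same inequality follows from (2), with $K=M+2$. Dividing by $h$ and letting $h\to0$, then $\eta\to0$, gives $\varphi_t+\bar H(q)\le0$.

So $G^*$ is a subsolution of the effective equation. Symmetrically, $G_*$ is a supersolution. Comparison gives $G^*=G_*$. ∎

## 6. Proof of Theorem 2

Let $|p|=1$, and let $u(\cdot,\cdot\,;s)$ be the solution with data $p\cdot x$ at time $s$. The function $u(x,t;s)-p\cdot x$ is periodic in $x$. Call its maximum $a^+(s,t)$ and its minimum $a^-(s,t)$. By comparison, $a^+$ is subadditive, $a^-$ is superadditive, and $|a^\pm(s,t)|\le(1+M)(t-s)$.

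(a) Let $\bar V(t)$ be the spatial mean of $V$, and let $\xi'=\bar V$. In the frame moving with $\xi$, the velocity is $V(x+\xi(t),t)-\bar V(t)$, and $a^+-a^-$ is unchanged. So for this part we may assume that $V$ has mean zero, after doubling $M$. Then (D) holds with $\theta=1/2$ and $R_0=CM$.

Half-planes are unions of discs of radius $2\ell$. Theorem 1 therefore gives $u(y,t+T;s)\le u(x,t;s)$ for $|x-y|\le1$. Every $y$ is within distance 1 of a minimum point of $u(x,t;s)-p\cdot x$. Hence

$$a^+(s,t+T)\le a^-(s,t)+1\le a^-(s,t+T)+1+(1+M)T.$$

Together with the trivial bound for $t-s\le T$, this proves

$$a^+(s,t)-a^-(s,t)\le C(d,M).\tag{6}$$

(b) Let $\omega$ be a time period, with $\omega=1$ for steady flows. By Fekete's lemma and (6), there is $\bar H(p)$ such that

$$a^-(0,k\omega)\le-k\omega\bar H(p)\le a^+(0,k\omega)\qquad\text{for all }k\ge1.$$

This gives the stated bound on $u_p$.

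(c) By Kingman's subadditive ergodic theorem, $a^+(0,t)/t$ converges almost surely to a constant $-\bar H(p)$. This holds simultaneously for all $p$ in a countable dense subset of $S^1$.

In both (b) and (c), (6) gives $a^\pm(s,s+t)=a^+(0,s+t)-a^+(0,s)+O(1)$. Hence

$$u(x,s+t;s)=p\cdot x-t\bar H(p)+o(t),$$

uniformly in $x$ and in $0\le s\le Nt$. By (6), Lemma 10 applies with $U=u(\cdot,\cdot\,;s)$. Taking $n$ large gives (5), so (1) homogenizes. ∎

## 7. Proof of Theorem 3

Solutions depend continuously on $V$, so all quantities below are Borel functions of $V$.

### 7.1. Concentration in cases (a) and (b)

Let $r_0$ be the range of dependence. Put $b=2\ell+\rho(r_0)+\rho(T)+r_0+3$. For a nonempty set $S$, define

$$S^+=S+B_b,\qquad\tau_s(S)=\inf\{t\ge0:0\in\Phi_{s,s+t}S^+\},\qquad\tau(S)=\tau_0(S),\qquad m(S)=\mathbb E\tau(S).$$

By stationarity, $m(S)=\mathbb E\tau_s(S)$ for every $s$. The function $m$ decreases as $S$ grows. From (2) and (4),

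$$c\operatorname{dist}(0,S)-C\le\tau_s(S)\le C(1+\operatorname{dist}(0,S)),\qquad m(S)\le m(S+B_r)+T\lceil r\rceil.\tag{7}$$

For the last inequality, wait for time $T\lceil r\rceil$ and use stationarity. Also, $\tau(S\cap B_j)$ decreases to $\tau(S)$ as $j\to\infty$. This lets us pass from bounded to unbounded sets.

For bounded $S$ and an integer $k\ge0$, let $Q_k=Q_k(S)$ be the union of the closed unit lattice squares that meet $\bigcup_{t\le k}\Phi_tS^++B_1$. This random set takes finitely many values. Put $t_1=T\lceil b+3\rceil$.

**Lemma 12.** *For bounded $S$ there is a filtration $(\mathcal G_k)$, to which $Q_k$ and $\tau(S)\wedge k$ are adapted, such that*

$$0\le\mathbb E[\tau(S)\mid\mathcal G_k]-\tau(S)\wedge k-m(Q_k)\le t_1.\tag{8}$$

*For every nonempty $S$ and $\lambda>0$,*

$$\mathbb P(|\tau(S)-m(S)|>\lambda)\le2\exp\Big(-\frac{c\lambda^2}{1+\operatorname{dist}(0,S)}\Big).\tag{9}$$

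*Proof.* By (2), $\Phi_tS^+\subset Q_k^+$ for $t\le k+r_0$. By (4), $Q_k^+\subset\Phi_{k+t_1}S^+$. Comparison gives

$$\tau_{k+r_0}(Q_k)\le\tau(S)-\tau(S)\wedge k\le t_1+\tau_{k+t_1}(Q_k).$$

So (8) follows if, for each fixed $Q$ and $s\ge k+r_0$, the variable $\tau_s(Q)$ is independent of every event $A\cap\{Q_k=Q\}$ with $A\in\mathcal G_k$.

In case (a), this holds with $\mathcal G_k=\sigma(V(\cdot,t):t\le k)$.

In case (b), let $\mathcal F(Q)$ be generated by $V|_Q$. For closed $Q$, a Borel function of $V$ that depends only on $V|_Q$ is $\mathcal F(Q)$-measurable, by Souslin's theorem. We use the following observation: a solution remains a solution if $V$ is changed only where that solution is locally constant.

First, represent $\Phi_tS^+$ by a nonpositive solution. If $Q_k=Q$, then up to time $k$ this solution vanishes near the complement of the interior of $Q$. So the event $\{Q_k=Q\}$, and the value of $\tau(S)\wedge k$ on it, are determined by $V|_Q$. Since $Q_k$ increases with $k$,

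$$\mathcal G_k=\{A:\ A\cap\{Q_k=Q\}\in\mathcal F(Q)\text{ for all }Q\}$$

is a filtration, and both quantities are adapted to it.

Second, (2) for $t\le T$ and Theorem 1 for $t\ge T$ show that $\Phi_t(Q+B_{b-1})\supset Q+B_{r_0+1}$. So the solution with data $\max\{\operatorname{dist}(\cdot,Q),b-1\}$ is constant on $Q+B_{r_0+1}$ for all time. Its sublevel set at level $b$ is $\Phi_tQ^+$. Thus $\tau(Q)$ depends only on $V$ outside $Q+B_{r_0}$, and is independent of $\mathcal F(Q)$. This proves (8).

By (2), $Q_k\subset Q_{k+1}\subset Q_k+B_C$. By (7) and (8), the martingale $\mathbb E[\tau(S)\mid\mathcal G_k]$ has bounded increments. It starts within $t_1$ of $m(S)$, because $Q_0$ is deterministic. It equals $\tau(S)$ after $C(1+\operatorname{dist}(0,S))$ steps. Azuma's inequality gives (9) for bounded $S$, and truncation gives the general case. ∎

Corollary 8 is unavailable for unsteady flows. We replace it with locality of the *expected* arrival time.

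**Lemma 13.** *There are $C,C_1$ with the following property. Let $n\ge T$ be an integer, $\operatorname{dist}(0,S)\le r$, and $S\cap B_R\subset S'$, where $R\ge(1+r)e^{C_1n}$. Then*

$$m(S')\le m(S)+C(1+r/n).$$

*Proof.* We may assume that $S,S'$ are bounded. Put $\nu=\lfloor n/T\rfloor$ and $J=e^{C_0n}+b+3$. We prove by induction on $j$ that

$$\operatorname{dist}(0,S)\le j\nu\ \text{ and }\ S\cap B_{1+jJ}\subset S'\quad\Longrightarrow\quad m(S')\le m(S)+j(T+t_1).$$

For $j=0$, we have $m(S')=0$.

For $j\ge1$, let $S''=S'+B_1$. Lemma 9 gives

$$\Phi_tS^+\cap B_{4+(j-1)J}\subset\Phi_t(S'')^+\qquad(t\le n).$$

Therefore

$$\tau(S'')\wedge n\le\tau(S)\wedge n,\qquad Q_n(S)\cap B_{1+(j-1)J}\subset Q_n(S'').$$

Also, $\operatorname{dist}(0,Q_n(S))\le(j-1)\nu$ by (4). So the induction hypothesis applies to each realization of the pair $Q_n(S),Q_n(S'')$. Using (7) and the expectation of (8),

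$$m(S')\le T+t_1+\mathbb E\big[\tau(S'')\wedge n+m(Q_n(S''))\big]\le j(T+t_1)+m(S).$$

Take $j=\lceil r/\nu\rceil$. ∎

### 7.2. Planar speeds in cases (a) and (b)

Fix $|p|=1$. Put $\Pi_r=\{p\cdot x<-r\}$ and $a(r)=m(\Pi_r)$. We claim that

$$|a(r+r')-a(r)-a(r')|\le Cr^{2/3}\qquad(1\le r'\le r).\tag{10}$$

By (7), we may assume that $r$ is large. Set

$$S=\Pi_{r+r'},\qquad n=\lceil r^{1/3}\rceil,\qquad R=(1+2r)e^{C_1n},\qquad k_\pm=\lfloor a(r)\pm C_2r^{2/3}\rfloor.$$

The arrival time $\tau^y$ of $\Phi_tS^+$ at a point $y$ has the law of $\tau(\Pi_{r+r'+p\cdot y})$. Take $C_2$ large. By monotonicity, (7), (9) and a union bound, with probability at least $1-1/r$ every $y\in\mathbb Z^2\cap B_{R+4}$ satisfies

$$p\cdot y\le1-r'\ \Rightarrow\ \tau^y<k_+,\qquad p\cdot y\ge-4-r'\ \Rightarrow\ \tau^y>k_-+T.$$

Replace $S$ by its intersection with a sufficiently large disc. This changes $m(S)$ by at most 1, and the event still has probability at least $1-2/r$. On this event,

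$$\Pi_{r'}\cap B_R\subset Q_{k_+},\qquad Q_{k_-}\cap B_R\subset\Pi_{r'},\qquad\tau(S)>k_-.$$

The middle inclusion holds because, by Theorem 1, each point of $Q_{k_-}$ is within distance 4 of a lattice point that is burnt by time $k_-+T$.

On this event, Lemma 13 gives

$$m(Q_{k_+})\le a(r')+Cr^{2/3},\qquad m(Q_{k_-})\ge a(r')-Cr^{2/3}.$$

Take expectations in (8) with $k=k_\pm$. The complementary event contributes $O(1)$, by (7). This proves (10).

By (10), the limit $\lim_j2^{-j}a(2^jr)$ exists and is within $Cr^{2/3}$ of $a(r)$. It is additive and monotone in $r$, hence linear. Write it as $r/\bar H(p)$. By (7), $c\le\bar H(p)\le C$, uniformly in $p$. Together with (9) and $\Pi_r^+=\Pi_{r-b}$, this proves the quantitative statement in Theorem 3.

### 7.3. Homogenization in cases (a) and (b)

Fix a small $\eta>0$, and write $\bar H=\bar H(p)$. For integers $t$, define

$$I_t=\Pi_{(\bar H-\eta/2)t}\cap B_{Kt/2},\qquad O_t=\Pi_{(\bar H+\eta/2)t}\cup(\mathbb R^2\setminus B_{Kt/2}).$$

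Use Lemma 13, choosing first $n$ and then $K$ large, independently of $p$. For large $t$ we get

$$m(I_t)\le(1-2c\eta)t,\qquad m(O_t)\ge(1+2c\eta)t.$$

By (9) and Borel–Cantelli, almost surely for all large integers $t$,

$$\tau(I_t)\le(1-c\eta)t,\qquad\tau(O_t)\ge(1+c\eta)t,$$

simultaneously for all translates of $V$ by $(x,s)\in\mathbb Z^3$ with $|x|,|s|\le t^2$. By Theorem 1, for each such translate and all $|t'-t|\le2$,

$$\bar B_1\subset\Phi_{t'}I_t^+,\qquad\bar B_1\cap\Phi_{t'}O_t^+=\emptyset.\tag{11}$$

Now let $G,x,s,t$ be as in (5). Call the maximum there $\alpha$ and the minimum $\beta$. Let $x'$ be a lattice point nearest to $x$. By (2), for a suitable $C$ and large $t$,

$$x'+I^+_{\lfloor t\rfloor}\subset\big\{G(\cdot,\lceil s\rceil)<\alpha+p\cdot x-(\bar H-\eta/2)t+C\big\},$$

$$\big\{G(\cdot,\lceil s\rceil)<\beta+p\cdot x-(\bar H+\eta/2)t-C\big\}\subset x'+O^+_{\lfloor t\rfloor}.$$

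Evolve these inclusions to time $s+t$ and use (11). This gives (5). Taking countably many $p$ and $\eta$, Proposition 11 proves cases (a) and (b). ∎

### 7.4. Case (c)

Let $\tau(x,y)$ be the arrival time of $\Phi_tB_{2\ell}(x)$ at $y$. By (2), (4) and steadiness,

$$c|x-y|-C\le\tau(x,y)\le C(1+|x-y|),\qquad\tau(x,z)\le\tau(x,y)+\tau(y,z)+C.$$

In particular, $\tau$ is Lipschitz up to an additive constant.

By Kingman's theorem, $\tau(0,re)/r$ converges almost surely for each unit vector $e$. The Lipschitz bound makes the convergence uniform in $e$ and the limit translation invariant. Ergodicity and isotropy then make the limit a constant $1/c_*$.

By Egorov's theorem, the convergence is uniform on an event of probability at least $1-\delta$. By the ergodic theorem, for large $t$ each point of $B_{Nt}$ lies within $C\sqrt\delta Nt$ of a point at which the translated field belongs to this event. Letting $\delta\to0$, we find that almost surely, for every $N$,

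$$\sup_{x,y\in B_{Nt}}\big|\tau(x,y)-|x-y|/c_*\big|=o(t).$$

By Theorem 1, $y\in\Phi_sB_{2\ell}(z)$ for all $s>\tau(z,y)+T$. Hence, for $|z|=O(t)$ and $r$ comparable to $t$, the disc $B_r(z)$ lies between the sets $\Phi_{r/c_*\pm o(t)}B_{2\ell}(z)$. By the semigroup law, $\Phi_tB_r(z)$ lies between the discs $B_{r+c_*t\pm o(t)}(z)$.

Given $|x|\le Nt$ and $|p|=1$, put $z=x-Jtp$ with $J>c_*$. Let $U$ be the solution with data $|\cdot-z|$. We have just shown that

$$U(x,t)=(J-c_*)t+o(t).$$

If also $J\ge2K$, then

$$|U(y,0)-Jt-p\cdot(y-x)|\le K^2t/J\qquad\text{on }\bar B_{Kt}(x).$$

By Corollary 8, Lemma 10 applies to $U$. Choose first $n$ and then $J$ large. This gives (5) with $\bar H(p)=c_*$ for $s=0$, and hence for all $s$ by steadiness. Proposition 11 finishes the proof. ∎

## 8. Proof of Theorem 4

We work on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. Put $f=V_3=c\sin x_2+b\cos x_1$.

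*Step 1: a thin invariant tube.* For $a=0$, the horizontal motion is Hamiltonian with Hamiltonian $f$. For $|b-c|<h<b+c$, the curve $\{f=h\}$ is a closed orbit around the nondegenerate maximum of $f$. Call its period $\omega(h)$. The return map to $\{x_3=0\}$ has rotation number $2\pi/(h\omega(h))$ on this curve.

The analytic function $h\omega(h)$ is not constant. Indeed, $\omega$ diverges logarithmically as $h\downarrow|b-c|$, so $h\omega(h)$ tends to $\infty$ if $b\ne c$ and to $0$ if $b=c$. We can therefore fix $h$ near $b+c$ such that:

- the curve $\{f=h\}$ has curvature greater than $2/d$;
- the rotation number has nonzero derivative at $h$;
- the rotation number at $h$ is badly approximable.

For small $a$, the return map is analytic near the disc $\{f\ge h\}$ and preserves the area form $f\,dx_1dx_2$. Hence every nearby curve encircling the center meets its image.

Moser's twist theorem [SM, §§32–33] says that a circle with nonzero twist and badly approximable rotation number persists under small analytic perturbations having this intersection property. The invariant curve converges analytically to the original circle as the perturbation vanishes.

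The orbits through this curve form an invariant torus. So there are smooth functions $I=I_a$ on $\mathbb T^3$ such that $\{I=0\}$ is invariant and $I\to h-f$ in $C^2$ as $a\to0$. The function $V\cdot DI$ vanishes on $\{I=0\}$ and tends to zero in $C^1$. Since zero is a regular value of $h-f$,

$$|V\cdot DI|\le o(1)|I|\qquad(a\to0).\tag{12}$$

Write the average of $f$ over $\{f>h\}$ as $h+4\gamma$, where $\gamma>0$. Let $G$ be the solution with data $x_3$. Then $G-x_3$ is periodic and is $O(t)$.

*Step 2: inside the tube.* Because of the cutoff, $G_t+AV\cdot DG\le0$. So $G$ is nonincreasing along particle paths. The flow preserves volume and the tube $\{I<0\}$. Averaging over the tube gives, for small $a$,

$$\frac1{|\{I<0\}|}\int_{\{I<0\}}(G-x_3)\,dx\ \le\ -\frac{At}{|\{I<0\}|}\int_{\{I<0\}}f\,dx\ \le\ -A(h+3\gamma)t.\tag{13}$$

*Step 3: outside the tube.* On $\{I>0\}$, let

$$U=x_3+\log I-A(h+2\gamma)t.$$

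The level surface of $U$ through a point $y$ is the zero set of $I(x)-I(y)e^{y_3-x_3}$. When $I(y)$ and $a$ are small, this function is $C^2$-close to $h-f$ near $y$. So there is $\delta>0$, independent of small $a$, such that the mean curvature of these surfaces exceeds $1/d$ on $\{0<I<\delta\}$. There the burning term $F$ vanishes.

On $\{I\ge\delta\}$ we have $F^*(D^2U,DU)\le C$, with $C$ independent of $A$ and of small $a$. By (12), for small $a$ and $A>C/\gamma$,

$$U_t+F^*(D^2U,DU)+AV\cdot DU\le C+A\Big(f+\frac{V\cdot DI}I-h-2\gamma\Big)\le C-A\gamma<0$$

on $\{I>0\}$.

The periodic function $G-U$ tends to $+\infty$ at the tube. By the supersolution property of $G$, its minimum over $\{I>0\}\times[0,t]$ is attained at time zero. Therefore

$$\limsup_{t\to\infty}\frac{-G(x,t)}t\le A(h+2\gamma)\qquad\text{whenever }I(x)>0.$$

If $-G/t$ converged everywhere to one constant, then (13) and dominated convergence would make that constant at least $A(h+3\gamma)$. This is a contradiction. ∎
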